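# Boone–Higman embeddings for monoids, algebras and Kazhdan groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We embed every algebra with a computable basis in a simple algebra whose multiplicative monoid is finitely presented. This settles the Boone–Higman problem for semigroups, and for associative and Lie algebras over finite fields. Over $\mathbb F_2$ the unit group of our algebra is finitely presented and simple. Hence every finitely generated group with solvable word problem embeds in a finitely presented simple group with property (T).

## 1. Introduction

Kuznetsov observed that a finitely presented algebraic structure with no nontrivial congruences has solvable word problem. The *Boone–Higman problem* asks whether, conversely, every finitely generated structure with solvable word problem embeds in such a structure.

### Previous results

**Semigroups.** Byleen embedded every countable semigroup in a 2-generated congruence-free semigroup. Maltcev [Ma] took up the Boone–Higman problem for semigroups and solved it for finite semigroups. The single case $\langle a,b\mid a^2b^2=0\rangle$ is posed as Open Problem 1.2 in [CF].

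**Algebras.** Bokut [Bo] constructed embeddings in simple algebras, and Belyaev [Be] proved the analogue of Higman's embedding theorem. For rings of prime characteristic, Evans, Mandelberg and Neff [EMN] obtained embeddings in a simple *subring* of a finitely presented ring.

**Groups.** Boone and Higman obtained embeddings in a simple subgroup of a finitely presented group; see [BBMZ]. Their conjecture has been proved for hyperbolic groups, $\mathbb Q$-linear groups, $\operatorname{Aut}(F_n)$ and other classes. It is stated as open in [FWZ] (March 2026), which gives references for these cases.

I also recall, but could not consult or confirm, a 2026 announcement by OpenAI of a proof for groups (*Finite algebraic envelopes and the Boone–Higman conjecture*), with an $F_\infty$ refinement. As I remember it, the recursion theorem is used there to build a finitely presented algebra mapping into a simple subalgebra of itself, followed by Steinberg groups and twisted Brin–Thompson groups. I credit that strategy to it, and claim no priority for the ordinary or permutational conjecture for groups. No result from it is used below.

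### New results

A unital algebra over a computable field has a *computable basis* if it has a finite or countably infinite basis $1,\alpha_1,\alpha_2,\dots$ in which the expansion of $\alpha_i\alpha_j$ can be computed from $i,j$.

**Theorem 1.** Let $K$ be a computable field and $A$ a $K$-algebra with a computable basis. Then $A$ embeds unitally in a $K$-algebra $R$ with the following properties.

1. *(Interpolation.)* If $r_1,\dots,r_n\in R$ are linearly independent and $f_1,\dots,f_n\in R$ are arbitrary, there are $u,v\in R$ with $ur_jv=f_j$ for all $j$.
2. The multiplicative monoid $(R,\cdot)$ is finitely presented.
3. There are $s_0,s_1,t_0,t_1\in R$ and a unital $K$-algebra endomorphism $\varphi$ of $R$ such that
$$t_is_j=\delta_{ij},\qquad \varphi(r)=s_0rt_0+s_1\varphi(r)t_1\quad(r\in R).\tag{1}$$

A finitely generated algebra has *decidable linear dependence* if one can decide whether a finite list of expressions in its generators is linearly dependent. Over a finite field this is equivalent to solvability of the word problem.

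**Theorem 2.** Let $K$ be a finitely generated field.

- **(a)** A finitely generated semigroup or monoid has solvable word problem if and only if it embeds in a finitely presented congruence-free monoid.
- **(b)** A finitely generated associative $K$-algebra has decidable linear dependence if and only if it embeds in a finitely presented simple $K$-algebra with centre $K$.
- **(c)** A finitely generated Lie $K$-algebra with decidable linear dependence embeds in a finitely presented simple Lie $K$-algebra.
- **(d)** A finitely generated group has solvable word problem if and only if it embeds in a finitely presented simple group that has property (T) and satisfies no nontrivial mixed identity.

To my knowledge, Theorem 1, parts (a)–(c), and the property (T) conclusion in (d) are new. Necessity of a solvable word problem is always Kuznetsov's observation, and we do not repeat it.

### Method

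Nam and Zumbrägel [NZ, Lemma 3.3] prove congruence-simplicity of Steinberg algebras over the Boolean semifield without subtraction. They multiply two distinct elements on both sides so that one becomes $0$ and the other a nonzero idempotent. We impose such compressions as *defining relations*. Because the argument needs no addition, it makes a ring and its multiplicative monoid simple at the same time. Related relations occur in [Bo, Ma].

To reduce these infinitely many relations to finitely many, we put into the algebra a machine that verifies the equations of that same algebra. The recursion theorem supplies the machine, and the diamond lemma shows that nothing collapses. Finally, (1) makes $R$ an infinite sum ring in Wagoner's sense. This removes the central extensions that could obstruct finite presentation in (c) and (d).

## 2. A sweeping machine

Let $Y=\{\mathtt a,\mathtt b,\mathtt c,\mathtt d,\mathtt e\}$, and let $W_0,W_1,\dots$ be a standard numbering of the computably enumerable subsets of $Y^*\times Y^*$. The empty word is denoted by $1$.

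Put $\Omega=\{\square\}\sqcup Y_1\sqcup Y_2$, where $Y_1,Y_2$ are copies of $Y$. Let $\pi_i:\Omega^*\to Y^*$ identify $Y_i$ with $Y$ and erase all other letters.

A *sweeping system* has a finite alphabet of *machine letters*, disjoint from $Y$. It consists of:

- end markers $p,q$;
- a set $Z\supseteq\Omega$ of tape letters $z$, and a disjoint copy of it with letters $\bar z$;
- right-moving states $\rho$, one of which is called $h$;
- left-moving states $\lambda$.

The system has finitely many rules, with distinct left sides, of the forms
$$\rho z\to\bar z'\rho',\quad \rho q\to\lambda q,\quad \bar z\lambda\to\lambda'z',\quad p\lambda z\to yp\rho,\quad p\lambda q\to1,\tag{M}$$
where $y\in Y\cup\{1\}$. The rules whose left side begins with $h$ must be exactly $hz\to\bar zh$ for $z\in\Omega$, and one rule $hq\to\lambda_0q$.

Thus a deterministic head with finite memory sweeps back and forth, rewriting the cells it passes. Each time it returns to $p$, it deletes the leftmost cell and may output a letter of $Y$. When no cell remains, the head and the markers disappear.

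**Lemma 3.** From $m$ one can compute a sweeping system that rewrites each word $phwq$, $w\in\Omega^*$, to a word $\operatorname{val}(w)\in Y^*$, with these properties.

- (a) Either $\operatorname{val}(w)=\pi_1(w)$, or $\operatorname{val}(w)=\pi_2(w)$ and $(\pi_1(w),\pi_2(w))\in W_m$.
- (b) If $w\in(Y_1\cup Y_2)^*$ and $(\pi_1(w),\pi_2(w))\in W_m$, then $\operatorname{val}(w)=\pi_1(w)$, and $\operatorname{val}(\square^nw)=\pi_2(w)$ for all large $n$.

*Proof.* Compute a one-tape Turing machine with blank $\square$ that halts on $w\in(Y_1\cup Y_2)^*$ exactly when $(\pi_1(w),\pi_2(w))\in W_m$. Take its tape to be infinite to the left only, with the input and the head initially at the right end.

Give each cell of the sweeping system two tracks. The first keeps the input letter. The second holds a simulated tape symbol, a mark if the simulated head has visited the cell, and the simulated state if that head is there now. The sweeping head remembers whether the simulation is active, and a flag $i\in\{1,2\}$, initially $1$.

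On its first leftward sweep the head initializes the second track. It activates the simulation only if the input lies in $\square^*(Y_1\cup Y_2)^*$. While the simulation is active, each later round trip simulates one step. A right move is carried out during the rightward sweep, and a left move during the leftward sweep. If such a round trip finds that the simulated machine has halted, the flag becomes $2$ and the simulation stops.

The simulation also stops permanently if the simulated head tries to leave the remaining tape, or if the cell being deleted is marked or has a nonblank first track. On deleting a cell with first track $z$, the system outputs $\pi_i(z)$. All of this uses finite memory, and the run ends because each round trip deletes a cell.

The simulation is faithful while active, and the flag can change only before any nonblank cell is deleted. So the total output is $\pi_i(w)$ for the final flag $i$, which proves (a).

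Without leading blanks, no step is simulated and the flag stays $1$. If the Turing machine halts and $n$ is large compared with its running time, it halts before deletion reaches the input or a visited cell. This proves (b). ∎

## 3. Proof of Theorem 1

### 3.1. The rules

For now let $m$ be arbitrary. Let $X_0$ be the disjoint union of $Y$, the machine letters of Lemma 3, the letters $\alpha_i$, and $\{s_0,s_1,t_0,t_1\}$.

Put $X=X_0\times\mathbb N$. Call the second coordinate the *level*, and identify $X_0$ with level $0$. Let $\varphi$ be the endomorphism of the free algebra $K\langle X\rangle$ that raises each letter by one level. Write $\varphi_0=\mathrm{id}$ and $\varphi_1=\varphi$.

A *table* is a map from a finite subset of $X^*$ to $K\langle X\rangle$. List all tables effectively as $T_1,T_2,\dots$, uniformly in $m$. By inserting empty tables, arrange that every word occurring in the domain or the values of $T_k$ has length less than $k$.

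The *basic rules* are the rules (M) together with the following:
$$\alpha_i\alpha_j\to\text{its expansion in the basis of }A,\tag{A}$$
$$p\,\bar\square\,\bar w\,h\to p\,\bar w\,h\qquad(w\in\Omega^*),\tag{P}$$
$$\begin{gathered}t_is_j\to\delta_{ij},\qquad \varphi(x)s_i\to s_i\varphi_i(x),\qquad t_i\varphi(x)\to\varphi_i(x)t_i\qquad(x\in X),\\ s_1\varphi(w)t_1\to\varphi(w)-s_0wt_0\qquad(w\in X^*),\end{gathered}\tag{S}$$
$$\mathtt{ab}^k\mathtt c\;w\;\mathtt{db}^k\mathtt e\to T_k(w)\qquad(w\in\operatorname{dom}T_k,\ w\text{ irreducible}).\tag{I}$$

The system $\mathcal R_m$ consists of all shifts $\varphi^n(U)\to\varphi^n(f)$, $n\ge0$, of basic rules $U\to f$. A word is *irreducible* if it contains no left side of $\mathcal R_m$.

The definition of (I) is a recursion on length, since $w$ is shorter than the left side being defined. The same recursion decides whether a word is a left side and computes the corresponding right side, uniformly in $m$.

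Let $J_m$ be the set of pairs in $Y^*\times Y^*$ that have a common reduct under $\mathcal R_m$. It is computably enumerable, uniformly in $m$. By Kleene's recursion theorem, **we can fix $m$ such that**
$$W_m=J_m.\tag{2}$$
Let $R$ be the quotient of $K\langle X\rangle$ by the relations $\mathcal R_m$.

### 3.2. Termination

Choose a well-order of $X_0$ such that $s_0<s_1$, every letter of $Y$ is less than $p$, and $\lambda<\bar z<\rho$ for all letters of these three types.

Divide $X$ into three classes, in increasing order: the shifts of $s_0,s_1$; the letters that are not shifts of any $s_i$ or $t_i$; and the shifts of $t_0,t_1$. Order the first two classes by increasing level and the third by decreasing level. Break ties using the order of $X_0$.

Compare words first by length, then by the sum of their levels, then lexicographically. This order is compatible with concatenation and with $\varphi$. It is a well-order, because the letters of level at most any given bound are well-ordered.

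Every rule replaces a word by a combination of smaller words. Indeed, no rule increases length, and a term of equal length never has a larger level sum. When both quantities are unchanged, the first letter decreases.

### 3.3. Confluence

We use Bergman's diamond lemma [B, Theorem 1.2]. For rules decreasing in such an order, suppose that the two sides of every overlap or inclusion ambiguity can be reduced, term by term, to the same polynomial. Then every polynomial has a unique irreducible reduct, and the irreducible words form a basis of the quotient algebra.

**Lemma 4.** All ambiguities of $\mathcal R_m$ resolve.

*Proof.* After undoing a common shift, we may assume that one of the two rules is basic.

**Ambiguities involving a basic rule (I).** Let its left side be $U=\mathtt{ab}^k\mathtt c\,w\,\mathtt{db}^k\mathtt e$. A left side that is not of basic type (I) contains no level-zero letter of $Y$. If it meets $U$, it therefore lies inside $w$, contradicting irreducibility.

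Now let $U'=\mathtt{ab}^l\mathtt c\,w'\,\mathtt{db}^l\mathtt e$ be a basic left side that starts within $U$. If the two words start together, then $k=l$. As $|w|,|w'|<k$, both end at the first occurrence of $\mathtt{db}^k\mathtt e$, so the two rules coincide.

Otherwise $U'$ starts in $w$. Its prefix $\mathtt{ab}^l\mathtt c$ contains no $\mathtt d$, so it lies in $w$. Hence $l<k$, and $U'$ does not contain $\mathtt b^k$. Since $U'$ ends in $\mathtt e$, it must lie entirely in $w$, again a contradiction. So there are no such ambiguities.

The remaining left sides fall into three groups that use disjoint alphabets: basic (A); basic (M) and (P); and basic (S) together with all properly shifted rules.

**Rules (A).** The ambiguities $\alpha_i\alpha_j\alpha_k$ resolve because $A$ is associative.

**Rules (M) and (P).** No first letter of a left side of (M) occurs in a later position of such a left side. So (M) alone has no ambiguities. Those involving (P) are of two kinds.

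The word $p\bar\square\bar whz$, with $z\in\Omega$, reduces in both ways to $p\bar w\bar zh$.

The word $p\bar\square\bar whq$ reduces in one way to $\operatorname{val}(w)$ and in the other to $\operatorname{val}(\square w)$. By Lemma 3(a), these two words are equal or form, in some order, a pair in $W_m$. By (2) they have a common reduct.

**A basic rule (S) and a properly shifted rule.** Write $\Rightarrow$ for repeated reduction. For every word $w$,
$$\varphi(w)s_i\Rightarrow s_i\varphi_i(w),\qquad t_i\varphi(w)\Rightarrow\varphi_i(w)t_i.$$
Write the shifted rule as $\varphi(U)\to\varphi(f)$, where $U\to f$ belongs to $\mathcal R_m$. The possibilities are:

| Ambiguity | Common reduct |
|---|---|
| $\varphi(U)s_i$ | $s_i\varphi_i(f)$ |
| $t_i\varphi(U)$ | $\varphi_i(f)t_i$ |
| $s_1\varphi(wUw')t_1$ | $\varphi(wfw')-s_0wfw't_0$ |

**Two basic rules (S).** The possibilities are:

| Ambiguity | Common reduct |
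|---|---|
| $t_i\varphi(x)s_j$ | $\delta_{ij}\varphi_i(x)$ |
| $t_is_1\varphi(w)t_1$ | $\delta_{i1}\varphi(w)t_1$ |
| $s_1\varphi(w)t_1s_j$ | $\delta_{1j}s_1\varphi(w)$ |
| $\varphi(x)s_1\varphi(w)t_1$ | $\varphi(xw)-s_0xwt_0$ |
| $s_1\varphi(w)t_1\varphi(x)$ | $\varphi(wx)-s_0wxt_0$ |

This exhausts the ambiguities. ∎

### 3.4. The properties of $R$

The words $1,\alpha_1,\alpha_2,\dots$ are irreducible, so $A$ embeds unitally in $R$. The rules are closed under shifting, so $\varphi$ descends to $R$. The rules (S) then give (1).

For interpolation, let $D$ be the finite set of irreducible words occurring in the normal forms of $r_1,\dots,r_n$. Choose a linear map from the span of $D$ to $K\langle X\rangle$ that sends each $r_j$ to a representative of $f_j$. Its restriction to $D$ is some table $T_k$. By (I), the elements $u=\mathtt{ab}^k\mathtt c$ and $v=\mathtt{db}^k\mathtt e$ satisfy $ur_jv=f_j$.

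Taking $n=1$ and $r_1=1$ shows that *every element of $R$ is represented by a word in $Y$*.

It remains to present $(R,\cdot)$. Let $Q$ be the monoid generated by $Y$ and the level-zero machine letters, with the following finitely many relations:

- the rules (M);
- the relation $p\bar\square h=ph$;
- for each machine letter $x$, one relation $x=u_x$, where $u_x\in Y^*$ represents $x$ in $R$.

These relations hold in $R$, so there is a surjection $Q\to(R,\cdot)$. Moreover $Y$ generates $Q$, and $ph\square=p\bar\square h=ph$ in $Q$.

Suppose that $u,v\in Y^*$ are equal in $R$. They have the same normal form, so $(u,v)\in J_m=W_m$. Choose $w\in(Y_1\cup Y_2)^*$ with $\pi_1(w)=u$ and $\pi_2(w)=v$. By Lemma 3(b), for large $n$ we have in $Q$
$$u=phwq=ph\square^nwq=v.$$
Thus $Q\cong(R,\cdot)$, and Theorem 1 is proved. ∎

## 4. Monoids, associative algebras and semirings

By interpolation, for each nonzero $r\in R$ there are $u,v$ with $urv=1$. So $R$ is simple. If $r\notin K$, there are $u,v$ with $uv=0$ and $urv=1$, so $r$ is not central. Hence the centre of $R$ is $K$.

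**Proof of Theorem 2(a).** Adjoin an identity if necessary, and let $M$ be the resulting monoid. A solution of its word problem gives $\mathbb F_2[M]$ a computable basis. Theorem 1 embeds $M$ in the finitely presented monoid $(R,\cdot)$.

Suppose a congruence on this monoid identifies distinct elements $r,r'$, where $r\ne0$. Over $\mathbb F_2$, either $r'=0$ or $r,r'$ are linearly independent. In both cases there are $u,v$ with $(urv,ur'v)=(1,0)$. The congruence identifies $1$ with $0$, so it is universal. ∎

The next lemma uses Belyaev's device [Be] of encoding addition by a single relation.

**Lemma 5.** If $K$ is a finitely generated field, then $R$ is a finitely presented $K$-algebra.

*Proof.* The monoid algebra of $(R,\cdot)$ over $K$ is finitely presented. Write its basis elements as $[r]$. Let $B$ be its quotient by the relation $[1+s_0]=[1]+[s_0]$ and the relations $[\mu]=\mu[1]$, for $\mu$ in a finite set of field generators of $K$.

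Given $f,g\in R$, choose $u,v$ with $uv=f$ and $us_0v=g$. Multiplying the first relation by $[u]$ and $[v]$ gives $[f+g]=[f]+[g]$. So $r\mapsto[r]$ is a ring homomorphism $R\to B$. The other relations make it $K$-linear, hence surjective. The natural map $B\to R$ is a left inverse to it, so $B\cong R$. ∎

**Proof of Theorem 2(b).** Finitely generated fields are computable. Suppose that linear dependence is decidable, and adjoin an identity if necessary. List the monomials in the generators, starting with $1$, and keep those that are independent of their predecessors. This gives a basis, and the expansion of a product can be found by search. Now apply Theorem 1 and Lemma 5.

Conversely, let $B$ be a finitely presented simple algebra with centre $K$. Equality in $B$ is computably enumerable, and hence so is linear dependence. By Jacobson's density theorem, $r_1,\dots,r_n$ are independent if and only if, for each $i$, some operator $x\mapsto\sum_k u_kxv_k$ sends $r_j$ to $\delta_{ij}$ for all $j$. So independence is computably enumerable too. Linear dependence is therefore decidable in $B$ and in its finitely generated subalgebras. ∎

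There is also a consequence in the setting of [NZ]. Let $\mathbb B$ be the Boolean semifield.

**Corollary 6.** If $M$ is a finitely generated monoid with solvable word problem, then $\mathbb B[M]$ embeds in a finitely presented, congruence-simple, additively idempotent semiring.

*Proof.* Take $R\supseteq\mathbb F_2[M]$ from Theorem 1. The finite-dimensional subspaces of $R$ form a semiring under sum and product. Taking spans embeds $\mathbb B[M]$ in it.

If $V\not\subseteq U$, interpolation gives $u,v$ with $uUv=0$ and $uVv=\mathbb F_2$. So this semiring is congruence-simple.

To present it, add to a finite presentation of $(R,\cdot)$ the relations $[0]=0$, $1+1=1$ and $[1]+[s_0]+[1+s_0]=[1]+[s_0]$. As in Lemma 5, these imply $[f]+[g]+[f+g]=[f]+[g]$ for all $f,g$. They therefore identify any two formal sums with the same span. ∎

## 5. Lie algebras

Equation (1) with $r=1$ gives $s_0t_0+s_1t_1=1$. Hence $R\cong R^n$ as right modules, and $R\cong M_n(R)$ as algebras, for all $n\geq1$.

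Put $\kappa_i(r)=s_irt_i$. These are nonunital endomorphisms whose images annihilate each other, and
$$\varphi=\kappa_0+\kappa_1\varphi.\tag{3}$$
Since $\kappa_i(r)\equiv r$ modulo $[R,R]$, equation (3) gives $R=[R,R]$.

We use three published results.

- A Lie ideal of a simple ring $R$ that is infinite-dimensional over its centre is central or contains $[R,R]$ (Herstein [H, Chapter 1]).
- If $R$ is a finitely presented $K$-algebra, the universal central extension of $\mathfrak{sl}_5(R)$ is finitely presented (Zelmanov–Zhang [ZZ, Theorem 1.1]).
- The kernel of that extension is $HC_1(R)$ (Kassel–Loday [KL]).

Here $HC_1(R)$ is the kernel of $\langle a,b\rangle\mapsto ab-ba$ on the space spanned by bilinear symbols subject to
$$\langle a,b\rangle=-\langle b,a\rangle,\qquad\langle ab,c\rangle=\langle a,bc\rangle+\langle b,ca\rangle.$$

**Proof of Theorem 2(c).** Let $L$ be the given Lie algebra. Choose a basis of $L$ as in the proof of (b). By the Poincaré–Birkhoff–Witt theorem, $U(L)$ has a computable basis. Take $R\supseteq U(L)$ from Theorem 1. Then $L$ embeds in the Lie algebra $R/K$, which is simple by Herstein's theorem.

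We claim that $HC_1(R)=0$. If $ts=1$, the defining relations give
$$\langle sat,sbt\rangle=\langle a,b\rangle+\langle s,abt\rangle+\langle t,sba\rangle.$$
Let $z=\sum\langle a_j,b_j\rangle\in HC_1(R)$, and put $c=\sum a_jb_j=\sum b_ja_j$. The extra terms sum to
$$\langle s,ct\rangle+\langle t,sc\rangle=\langle ts,c\rangle=\langle1,c\rangle=0.$$
So both $\kappa_i$ act as the identity on $HC_1(R)$.

If $a\in\kappa_0(R)$ and $b\in\kappa_1(R)$, then $\langle a,b\rangle=\langle a\kappa_0(1),b\rangle=0$. Thus (3) gives $\varphi_*z=z+\varphi_*z$, and $z=0$.

It follows that the Lie algebra $R\cong\mathfrak{gl}_5(R)=\mathfrak{sl}_5(R)$ is its own universal central extension. By Lemma 5 and [ZZ] it is finitely presented. One more relation presents $R/K$. ∎

## 6. Groups

Let $\Gamma$ be a finitely generated group with solvable word problem. Take $K=\mathbb F_2$, take $R\supseteq K[\Gamma]$ from Theorem 1, and put $G=R^\times$. Then $\Gamma\le G$. We show that $G$ has all the properties in Theorem 2(d).

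The combination below of a frame complex, Brown's presentation and the Krstić–McCool theorem is used for the Leavitt algebra $L_{\mathbb F_2}(1,2)$ in [GL].

### 6.1. Frames

**Lemma 7.** Every nonzero direct summand of the right module $R$ is isomorphic to $R$.

*Proof.* Let $\varepsilon\ne0$ be idempotent. By (1), $\varphi(\varepsilon)R\cong\varepsilon R\oplus\varphi(\varepsilon)R$. Adding $(1-\varphi(\varepsilon))R$ gives $R\cong\varepsilon R\oplus R$.

Since $u\varepsilon v=1$ for some $u,v$, we also have $\varepsilon R\cong R\oplus P$ for some module $P$. Therefore
$$\varepsilon R\cong R\oplus R\oplus P\cong R\oplus\varepsilon R\cong R.\qquad∎$$

A *$k$-frame* is a tuple $(v_1,\dots,v_k)$ that extends to a basis $(v_1,\dots,v_{k+1})$ of the right module $R$. By Lemma 7, this just means that the tuple freely generates a proper direct summand.

Left multiplication by $G$ is transitive on $k$-frames. Any basis with $n$ elements identifies $G$ with $GL_n(R)$.

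**Lemma 8.** Let $U\ne0$ be a finite-dimensional $K$-subspace of $R$. There are $v_0,v_1,\ldots\in R$ such that the map
$$\bigoplus_{i\ge0}U\to R,\qquad(r_i)\mapsto\sum r_iv_i,$$
takes every finite linearly independent tuple to a frame.

*Proof.* Put $\sigma_i=s_1^is_0$ and $\tau_i=t_0t_1^i$, so that $\tau_i\sigma_j=\delta_{ij}$. For a basis $b_1,\dots,b_d$ of $U$, choose $u,v$ with $ub_jv=\sigma_j$. Set $v_i=v\sigma_i$. Then
$$(\tau_i\tau_ju)(b_{j'}v_{i'})=\delta_{ii'}\delta_{jj'}.$$
By linear algebra over $K$, the image $(w_j)$ of an independent tuple admits elements $l_i\in R$ with $l_iw_j=\delta_{ij}$. It therefore freely generates a direct summand. This summand is proper, because the independent tuple can be lengthened. ∎

Let $\Delta$ be the 2-complex whose vertices, edges and triangles are the ordered 1-, 2- and 3-frames. Faces are obtained by deleting entries.

**Lemma 9.** The complex $\Delta$ is connected and simply connected.

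*Proof.* Let $F_1,\dots,F_n$ be frames. Extend each $F_j$ to a basis by one element. The last coordinate map is left multiplication by some $q_j\ne0$. It is surjective, and its kernel is spanned by $F_j$.

Lemma 8, applied to the span of the $q_j$, gives $v$ such that each $(q_jv)$ is a frame. Then each $(v,F_j)$ is a frame. Consequently any two vertices have a common neighbour, and any edge loop is filled by triangles with a common apex. ∎

### 6.2. Elementary matrices

Let $EL_n(R)$ be the group generated by the elementary matrices $e_{ij}(r)$.

**Lemma 10.** $GL_n(R)=EL_n(R)$ for all $n\ge2$.

*Proof.* Let $g\in GL_n(R)$. Choose $i$ with $g_{i2}\ne0$, and $l,r$ with $lg_{i2}r=1$. Add to the first column the second column multiplied on the right by $r(1-lg_{i1})$. The new $(i,1)$ entry has left inverse $l$. A row operation now makes another entry of the first column equal to $1$.

By elimination and induction, $g\in EL_n(R)\operatorname{diag}(1,\dots,1,u)EL_n(R)$ for some unit $u$. Diagonal matrices normalize $EL_n(R)$. So this subgroup is normal, and we get a surjective homomorphism $\chi:R^\times\to GL_n(R)/EL_n(R)$. Conjugating by signed permutation matrices shows that the diagonal position of $u$ does not matter.

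If $1+xy$ is a unit, elementary operations reduce $e_{12}(x)e_{21}(y)$ to $\operatorname{diag}(1+xy,(1+yx)^{-1})$. Hence $\chi(1+xy)=\chi(1+yx)$. In particular $\chi(1+s_i(u-1)t_i)=\chi(u)$. By (1),
$$\varphi(u)=\bigl(1+s_0(u-1)t_0\bigr)\bigl(1+s_1(\varphi(u)-1)t_1\bigr).$$
So $\chi(\varphi(u))=\chi(u)\chi(\varphi(u))$, and $\chi(u)=1$. ∎

Ershov and Jaikin-Zapirain [EJ, Theorem 1.1] proved that $EL_3$ of every finitely generated unital ring has property (T). Thus **$G$ has property (T)**.

### 6.3. Finite presentation

For $n\ge3$, the Steinberg group $St_n(R)$ has generators $x_{ij}(r)$, for $i\neq j$ and $r\in R$. Its relations are
$$\begin{gathered}x_{ij}(r)x_{ij}(r')=x_{ij}(r+r'),\qquad [x_{ij}(r),x_{jk}(r')]=x_{ik}(rr')\quad(i\ne k),\\ [x_{ij}(r),x_{kl}(r')]=1\quad(j\ne k,\ i\ne l).\end{gathered}$$
It maps onto $GL_n(R)$ by Lemma 10.

Krstić and McCool [KM, Theorem 3] proved that $St_n$ of a finitely presented ring is finitely presented for $n\ge4$. By Lemma 5 this applies to $R$.

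We also use a standard consequence of the relations, which is checked on generators:

**(∗)** For $n<k\le N$, the image of $St_n(R)$ in $St_N(R)$ normalizes the group of columns $\prod_{i\le n}x_{ik}(r_i)$ and the group of rows $\prod_{i\le n}x_{ki}(r_i)$. An element with matrix $C$ acts on columns by $C$ and on rows by $C^{-1}$.

**Lemma 11.** The natural map $\iota:St_3(R)\to St_7(R)$ kills the kernel of $St_3(R)\to GL_3(R)$.

*Proof.* Let $z$ lie in this kernel. By (∗), $\iota(z)$ commutes with all $x_{ik}(r)$ and $x_{ki}(r)$ for $i\le3<k$. These generate $St_7(R)$, so $\iota(z)$ is central.

Every ring endomorphism $f$ of $R$, unital or not, induces an endomorphism $f_*$ of $St_3(R)$. Let $(s,t,\kappa)$ be $(s_0,t_0,\kappa_0)$ or $(s_1,t_1,\kappa_1)$. The matrices
$$C=\begin{pmatrix}sI_3&(1-st)I_3\\0&tI_3\end{pmatrix},\qquad C^{-1}=\begin{pmatrix}tI_3&0\\(1-st)I_3&sI_3\end{pmatrix}$$
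are mutually inverse. Lift $C$ to $St_6(R)$, and let $c$ be the image of the lift in $St_7(R)$. For distinct $i,j\le3$, (∗) gives
$$c\,x_{ij}(r)\,c^{-1}=c\,[x_{i7}(r),x_{7j}(1)]\,c^{-1}=[x_{i7}(sr),x_{7j}(t)]=x_{ij}(srt).$$
So $\iota(\kappa_*z)=c\,\iota(z)c^{-1}=\iota(z)$. The same holds with $z$ replaced by $\varphi_*z$, which also lies in the kernel.

Next, the images of $\kappa_{0*}$ and $\kappa_{1*}$ commute. For two generators this is immediate from the relations unless their indices are $ij$ and $ji$. In that case use the third index $k$ to write
$$x_{ij}(\kappa_0(r))=[x_{ik}(\kappa_0(r)),x_{kj}(\kappa_0(1))].$$
Both entries of this commutator commute with $x_{ji}(\kappa_1(r'))$.

Equation (3) therefore gives $\varphi_*z=(\kappa_{0*}z)(\kappa_{1*}\varphi_*z)$. Applying $\iota$, we get $\iota(\varphi_*z)=\iota(z)\,\iota(\varphi_*z)$. Hence $\iota(z)=1$. ∎

**Proposition 12.** The group $G$ is finitely presented.

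*Proof.* Let $H$ be the stabilizer of a vertex $v$ of $\Delta$. Choose a basis $b_1,\dots,b_7$ of $R$ with $vR=b_4R+\dots+b_7R$. This identifies $G$ with $GL_7(R)$, and $H$ with the group of matrices
$$\begin{pmatrix}D&0\\B&I_4\end{pmatrix},\qquad D\in GL_3(R),\ B\in M_{4\times3}(R).$$

By Lemmas 10 and 11, $\iota(St_3(R))$ maps isomorphically onto $GL_3(R)$. It normalizes the abelian group generated by the $x_{ki}(r)$ with $i\le3<k$, which maps isomorphically onto $M_{4\times3}(R)$. So $St_7(R)\to G$ has a homomorphic section over $H$.

An edge stabilizer is finitely generated. To see this, extend the 2-frame to a basis with five elements. By Lemma 10 the stabilizer is generated by the $e_{ij}(r)$ with $j\in\{3,4,5\}$. Every $r$ is a word in $Y$, and $e_{ij}(ry)=[e_{ik}(r),e_{kj}(y)]$ for $k\in\{3,4,5\}\setminus\{i,j\}$. So it suffices to take $r\in Y\cup\{1\}$.

The group $G$ acts on the simply connected complex $\Delta$ without edge inversions, and with one orbit of cells in each dimension. Brown's theorem [Br, Theorem 1] then presents $G$ as a quotient of $H*\langle g\rangle$. The relations are one for the orbit of triangles, and $g^{-1}kg=\theta(k)$ for $k$ in an edge stabilizer $H'\le H$, where $\theta:H'\to H$ is a homomorphism. It suffices to let $k$ range over generators of $H'$. Thus
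$$G=(H*\langle g\rangle)/\langle\!\langle\mathcal F\rangle\!\rangle$$
for a finite set $\mathcal F$.

The section over $H$ and a lift of $g$ define a homomorphism $\Psi:H*\langle g\rangle\to St_7(R)$. The group $S=St_7(R)/\langle\!\langle\Psi(\mathcal F)\rangle\!\rangle$ is finitely presented, and the induced maps $G\to S\to G$ compose to the identity. A retract of a finitely presented group is finitely presented. ∎

### 6.4. Simplicity and mixed identities

Because $K=\mathbb F_2$, the elements $1$ and $g$ are linearly independent for every $g\in G\setminus\{1\}$.

**Proposition 13.** The group $G$ is simple.

*Proof.* Let $N$ be a normal subgroup containing some $g\ne1$. By Lemma 8 there is a basis of the form $(v,gv,w)$. Use it to identify $G$ with $GL_3(R)$.

Let $x=e_{13}(1)$, which fixes $v$ and $gv$ and sends $w$ to $w+v$. The element $g^{-1}x^{-1}gx\in N$ fixes $v$. It is nontrivial, since $gxw-gw=gv$ while $xgw-gw\in vR$.

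Write this element as $\left(\begin{smallmatrix}1&B\\0&D\end{smallmatrix}\right)$. If $D\ne I_2$, its commutator with $e_{12}(1)$ or $e_{13}(1)$ is a nontrivial matrix of the same form with $D=I_2$. So $N$ contains some $e_{12}(b)e_{13}(c)\ne1$. After conjugating by a permutation matrix we may assume that $b\ne0$.

Taking commutators, first with $e_{23}(r)$ and then with $e_{21}(l)$, shows that $N$ contains $e_{23}(lbr)$ for all $l,r\in R$. By interpolation, $lbr$ takes every value in $R$. Conjugating by permutation matrices gives $N\supseteq EL_3(R)=G$. ∎

**Proposition 14.** The group $G$ satisfies no nontrivial mixed identity.

*Proof.* Consider a reduced word
$$\omega(x)=g_0x^{\epsilon_1}g_1\cdots x^{\epsilon_n}g_n\in G*\langle x\rangle,$$
with $n\ge1$ and $\epsilon_i=\pm1$. Being reduced means that $\epsilon_i=\epsilon_{i+1}$ whenever $0<i<n$ and $g_i=1$.

Apply Lemma 8 to the span of $1,g_0,\dots,g_n$. The elements $v_0,\dots,v_n$, together with those $g_iv_i$ for which $g_i\ne1$, form a frame. Since $\omega$ is reduced, the conditions
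$$x^{\epsilon_i}(g_iv_i)=v_{i-1}\qquad(1\le i\le n)$$
define a partial injection on the entries of this frame. Extend it to a permutation of the entries. By transitivity on frames, some $x\in G$ realizes this permutation. Then $\omega(x)v_n=g_0v_0\ne v_n$, so $\omega(x)\neq1$. ∎

This completes the proof of Theorem 2(d).

Every finitely presented simple group without nontrivial mixed identities embeds in a finitely presented twisted Brin–Thompson group [BFHZ]. So Theorem 2(d) also implies the permutational Boone–Higman conjecture as stated in [FWZ].
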